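\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\Tor}{\operatorname{Tor}}
\nc{\Sym}{\operatorname{Sym}}
\nc{\Res}{\operatorname{Res}}
\nc{\disc}{\operatorname{disc}}
\nc{\gr}{\operatorname{gr}}
\nc{\tr}{\operatorname{tr}}
\nc{\Fr}{\operatorname{Fr}}
\nc{\BA}{\mathbb A}
\nc{\BC}{\mathbb C}
\nc{\BF}{\mathbb F}
\nc{\BN}{\mathbb N}
\nc{\BZ}{\mathbb Z}
\nc{\Ql}{\overline{\mathbb Q}_{\ell}}
\nc{\CE}{\mathcal E}
\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}
\nc{\CH}{\mathcal H}
\nc{\CI}{\mathcal I}
\nc{\CL}{\mathcal L}
\nc{\CS}{\mathcal S}
\nc{\CT}{\mathcal T}
\nc{\fF}{\mathfrak F}
\nc{\ff}{\mathfrak f}
\nc{\fL}{\mathfrak L}
\nc{\lra}{\longrightarrow}

\begin{document}

\title[Quantum groups and moments of $L$-functions]{Configuration spaces, small
quantum groups of indefinite type\\ and moments of quadratic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
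\maketitle

\section{Introduction}

\subsection{} Finkelberg and Schechtman \cite{fs} identified the stalks of
Goresky--MacPherson sheaves on configuration spaces with Hochschild complexes of
the triangular part $\ff$ of a quantum group. Their identification holds for an
arbitrary Cartan matrix. Here we study these complexes at a root of unity when the
Cartan matrix is indefinite, and we put the sheaves over a finite field. For the
star-shaped diagram with $r$ rays and a fourth root of unity, they control the $r$-th
moment of quadratic Dirichlet $L$-functions.

The paper has three principal results, Theorems \ref{bound}, \ref{sheaf} and
\ref{main}. They

--- bound the Hochschild homology of $\ff$, and of the bialgebras lying between $\ff$
and the free algebra, by a product over Lyndon words;

--- attach to a suitable such bialgebra a perverse sheaf over $\BF_q$, and compare its
Frobenius traces with those of the Goresky--MacPherson sheaf;

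--- prove the conjectured asymptotic formula for all moments, with the error exponent
$3/4$, when $q$ is large.

The last statement reads as follows. Let $q\equiv 1\pmod 4$, let $\CH_d$ be the set of
monic squarefree polynomials of degree $d$ over $\BF_q$, and let
$L(u,\chi_f)=\sum_m\left(\frac fm\right)u^{\deg m}$, the sum being over monic $m$.
{\em If $q\geq 16^r$, then for every $\epsilon>0$}
\begin{equation}
\label{intro}
\sum_{f\in\CH_{2g+1}}L(q^{-1/2},\chi_f)^r=q^{2g+1}P_r(g)+
O\bigl(q^{(3/4+\epsilon)2g}\bigr),
\end{equation}
{\em where $P_r$ is the polynomial predicted in \cite{cfkrs}, \cite{ak}.} The formula
holds with a weaker power saving as soon as $q>4^r$. We prove it with shifts.

\subsection{} Florea treated $r\leq 3$, and found the leading terms for $r=4$
\cite{f1}, \cite{f2}. For general $r$ the best result known to us combines the work of
Bergstr\"om, Diaconu, Petersen and Westerland \cite{bdpw} with the stability theorem
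of Miller, Patzt, Petersen and Randal-Williams \cite{mpprw}. It gives an error
$O(4^{g(r+1)}q^{(23/24)2g})$, hence an asymptotic formula for $q>2^{24(r+1)}$. We do
not use these works.

The exponent $3/4$ in (\ref{intro}) cannot be lowered for $r=3$, where Diaconu
\cite{di} found a secondary term of this size. Diaconu and Twiss \cite{dt} conjecture
such a term for all larger $r$. We do not compute the secondary terms.

\subsection{} Several ideas are borrowed. Quantum shuffle algebras were brought into
arithmetic statistics by Ellenberg, Tran and Westerland \cite{etw}. Sawin \cite{s}
defined multiple Dirichlet series by means of the sheaves of \cite{fs}, and Sawin and
Whitehead \cite{sw} related these series to the cohomology of quantum groups. We use
the extension of \cite{fs} to general bialgebras, due to Kapranov and Schechtman
\cite{ks}.

Theorem \ref{bound} combines Lyndon bases (\cite{kh}, \cite{le}) with Anick's
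resolution \cite{a}; a similar bound is used for finite dimensional algebras in
\cite{mpsw}. Section \ref{squares} is a variant of Lusztig's quantum Frobenius
\cite{l}; compare also \cite{an}.

The main point is that the bound of Theorem \ref{bound} stays useful for infinite
root systems. Most of its generators are exterior and can occur only once, so they
contribute $o(d)$ to the homological degree. The few polynomial generators
responsible for the main term in (\ref{intro}) are removed by adjoining divided
squares. This operation has a geometric description, and therefore commutes with
Frobenius.

\subsection{} {\em Notations.} $\BN$ is the set of non-negative integers, and
$[1,r]=\{1,\ldots,r\}$. For $\nu=\sum\nu_ii\in\BN[I]$ we set $|\nu|=\sum\nu_i$. The
Hilbert series of a graded space $V$ is denoted by $H_V$. For power series,
$F\preceq G$ means inequality of all coefficients.

Throughout, $q\equiv 1\pmod 4$ is a power of a prime $p$, and $\chi$ is the quadratic
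character of $\BF_q^*$. We fix $\ell\neq p$ and an isomorphism $\Ql\cong\BC$. Weights
and perverse sheaves are as in \cite{bbd}.

\newpage
\begin{center}
{\bf CHAPTER 1. Words and Hochschild complexes.}
\end{center}

\section{Leading words}

\subsection{} Let $I$ be a totally ordered set, possibly infinite, and let
$b:\BZ[I]\times\BZ[I]\lra\BC^*$ be a bicharacter. Let $\fF$ be the free algebra on
$I$, graded by $\BN[I]$, with the coproduct of \cite{fs}, \S 2 (we write $b(i,j)$ in
place of $\zeta^{i\cdot j}$).

The graded dual $\fF^*$ has a basis of words in $I$. Its coproduct is
deconcatenation. The product $u*v$ of two words is the sum of their shuffles; a
shuffle receives a factor $b(i,j)$ whenever a letter $j$ of $v$ is placed before a
letter $i$ of $u$. Let $B\subset\fF^*$ be the subalgebra generated by the letters.
Then $\ff=B^*$.

\subsection{}
\label{lyndon} Order words lexicographically. A {\em Lyndon word} is a non-empty word
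smaller than all its proper suffixes. We need three standard facts (\cite{r},
Chapter 5 and Theorem 6.1).

(i) Every word $w$ is uniquely a product $l_1\cdots l_k$ of Lyndon words with
$l_1\geq\ldots\geq l_k$.

(ii) If $l<l'$ are Lyndon words, so is $ll'$.

(iii) Every shuffle of the factors $l_1,\ldots,l_k$ in (i) is $\leq w$. The shuffles
equal to $w$ are those which permute equal factors.

Let $A\subset\fF^*$ be a graded sub-bialgebra containing $B$. A word is called {\em
leading} if it is the largest word occurring in some homogeneous element of $A$. The
number of leading words of degree $\nu$ is $\dim A_{\nu}$.

\subsection{Lemma}
\label{lead} {\em (a) A segment of a leading word is leading.

(b) Let $l_1>\ldots>l_k$ be Lyndon words. Then $l_1^{a_1}\cdots l_k^{a_k}$ is leading
if and only if every $l_j^{a_j}$ is leading.

(c) If $l$ is Lyndon, $b(l,l)=\pm1$ and $l^2$ is leading, then all powers of $l$ are
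leading.}

{\bf Proof.} (a) Let $uv$ be the largest word of $a\in A$. Take the coefficient of $u$
in the first factor of $\Delta(a)$. It is an element of $A$ with largest word $v$. The
argument for $u$ is the same.

(b) Multiply elements with largest words $l_j^{a_j}$. A shuffle decreases when one of
the shuffled words is replaced by a smaller word of the same degree. So, by
\ref{lyndon} (iii), the product has largest word $l_1^{a_1}\cdots l_k^{a_k}$. The
converse follows from (a).

(c) In the same way, multiply elements with largest words $l^a$ and $l^2$. No word of
the product exceeds $l^{a+2}$, and this word occurs with the Gaussian binomial
coefficient $\binom{a+2}{2}$ evaluated at $b(l,l)$. That coefficient is non-zero at
$1$, and equals $\lfloor a/2\rfloor+1$ at $-1$. $\Box$

Let $\Lambda$ be the set of leading Lyndon words. For $l\in\Lambda$ let
$h(l)\in\{2,3,\ldots,\infty\}$ be the least exponent for which $l^{h(l)}$ is not
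leading. Write $t^l$ for the monomial $t^{\nu}$, where $\nu$ is the degree of $l$.

\subsection{Theorem}
\label{bound} {\em Let $R=A^*$, a quotient algebra of $\fF$. Then
$$
\sum_{i,\nu}\dim\Tor_i^R(\BC,\BC)_{\nu}\ s^it^{\nu}\ \preceq\
\prod_{l\in\Lambda}(1+st^l)\prod_{l\in\Lambda,\ h(l)<\infty}
\frac{1}{1-s^2(t^l)^{h(l)}}.
$$}

{\bf Proof.} We pass twice to an associated graded algebra. By the spectral sequence
of the filtered bar complex, this can only increase the dimensions of $\Tor$.

We have $R=\fF/A^{\perp}$. The smallest words of the elements of $A^{\perp}$ are
exactly the non-leading words. Filter $R$ by the spans of the words $\geq w$. The
graded algebra $R_0$ has the leading words as a basis. The product of two of them is
their concatenation if that is leading, and zero otherwise.

Next filter $R_0$ by the number of Lyndon factors. By \ref{lyndon} (i), (ii), this
number is subadditive under concatenation. It is additive exactly when the
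concatenated sequence of factors is non-increasing. By Lemma \ref{lead}, the graded
algebra $R_1$ has generators $l\in\Lambda$ and relations
$$
l\cdot l'=0\quad(l<l'),\qquad l^{h(l)}=0.
$$
Its augmentation ideal is $\bigoplus_llR_1$. For $0<j<h(l)$ the right annihilator of
$l^j$ is
$$
l^{h(l)-j}R_1\oplus\bigoplus_{l'>l}l'R_1,
$$
the first summand being absent if $h(l)=\infty$. Iterating, we get the minimal free
resolution of $\BC$. Its generators are indexed by a finite set
$l_1<\ldots<l_k$ together with, for each $l=l_j$, a non-empty initial segment of the
sequence $l,\ l^{h(l)-1},\ l,\ l^{h(l)-1},\ldots$ (only the term $l$ if $h(l)=\infty$).
Each term adds $1$ to the homological degree. The generating series of these data is
the stated product. $\Box$

\section{Divided squares}
\label{squares}

\subsection{}
\label{defa} From now on all $b(i,j)$ are $\pm1$. Fix a finite subset $I_0\subset I$
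with $b(i,i)=-1$ for $i\in I_0$. Let $A\subset\fF^*$ be the subalgebra generated by
all letters and by the words $ii$, $i\in I_0$. It is a sub-bialgebra, since
$\Delta(ii)=ii\otimes1+i\otimes i+1\otimes ii$.

Let $\tilde\fL\subset A$ be the Lie algebra generated by the words $ii$ under the
commutator $[u,v]=u*v-v*u$. Set $\fL=\tilde\fL/(\tilde\fL\cap B)$. These spaces live
in degrees $\nu\in2\BN[I_0]$, for which $b(\nu,\cdot)=b(\cdot,\nu)=1$.

\subsection{Lemma}
\label{frob} {\em (a) For $u\in\tilde\fL$ we have
$\Delta(u)-u\otimes1-1\otimes u\in B\otimes B$.

(b) $H_A=H_B\cdot H_{\Sym\fL}$.}

{\bf Proof.} For $i\in I_0$ and a letter $j\neq i$, direct multiplication gives
$$
[ii,j]=\bigl(b(i,j)-b(j,i)\bigr)\,iji=b(i,j)\ i*j*i.
$$
Also $[ii,i]=0$. Hence $[\tilde\fL,B]\subset B$. Property (a) holds for the words
$ii$, and the last inclusion shows that it is preserved by commutators.

Let $F_kA$ be the span of the products of an element of $B$ and at most $k$ elements
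of $\tilde\fL$. By what we have proved, this is an exhaustive filtration of the
bialgebra $A$. In $\gr A$ the image of $\fL$ is central and primitive. We get a
surjection of bialgebras $B\otimes\Sym\fL\lra\gr A$. The primitive elements of the
source are spanned by the letters and $\fL$, and our map is injective on them. A map of
connected coalgebras which is injective on primitive elements is injective. $\Box$

\section{The star}

\subsection{}
\label{star} Let $I_0=\{0,1,\ldots,r\}$. Order $I$ so that the letters outside $I_0$
come first, followed by $0<1<\ldots<r$. Suppose that
$$
b(i,0)=-1,\qquad b(0,i)=1,\qquad b(i,j)=1\qquad(i,j\in[1,r],\ i\neq j).
$$
We assign to every letter a monomial in the variables $z=(y,x_1,\ldots,x_r)$. The
letter $0$ gets $y$, the letter $i\in[1,r]$ gets $x_i$, and each remaining letter gets
a monomial divisible by $y$. A word $w$ then gets a monomial $z^w$. In this section
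Hilbert series are series in $z$. Set $\Pi=\prod_{i=1}^r(1+x_i)$, and assume that
\begin{equation}
\label{hilb}
H_B=\frac{\Pi}{1-y\Pi}.
\end{equation}
Let $\fL'\subset\fL$ be the part of positive $y$-degree, and set
$\Lambda'=\Lambda-[1,r]$.

\subsection{Lemma}
\label{count} {\em (a) If $l\in\Lambda$ and $h(l)<\infty$, then $l$ has $y$-degree at
least $2$.

(b) The part of $\fL$ of $y$-degree $0$ is spanned by the words $ii$, $i\in[1,r]$, and
$H_{\fL'}\preceq(1-y\Pi)^{-1}$.

(c) $\sum_{l\in\Lambda'}z^l\preceq(1-y\Pi)^{-2}$.}

{\bf Proof.} Words in distinct letters $i,j\in[1,r]$ commute. This gives the first
assertion of (b). By Lemma \ref{lead} (c) we have $h(i)=\infty$ for $i\in[1,r]$. These
letters therefore account for the whole part of $A$ of $y$-degree $0$. So they are the
only elements of $\Lambda$ which begin with a letter of $[1,r]$.

Let $C$ be the generating series of the leading words which do not begin with a letter
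of $[1,r]$, the empty word included. By Lemma \ref{lead} (b),
$H_A=C\cdot\prod_i(1-x_i)^{-1}$. By Lemma \ref{frob} (b) and (\ref{hilb}),
\begin{equation}
\label{cc}
C=(1-y\Pi)^{-1}H_{\Sym\fL'}=1+y\Pi+O(y^2).
\end{equation}

For $S\subset[1,r]$ let $l_S$ be the Lyndon word consisting of $0$ followed by the
elements of $S$ in decreasing order. We claim that $l_S^2$ is leading. Consider the
operator
$$
D_i(w)=ii*w+i*w*i-w*ii,\qquad i\in[1,r],
$$
which preserves $A$. Let $w=0u0u'$, where $u,u'$ are words in $[1,r]-\{i\}$. Insert two
letters $i$ into $w$, and let $a\leq a'$ be the numbers of zeros preceding them. The
resulting word occurs in $D_i(w)$ with the coefficient
$$
(-1)^{a+a'}+(-1)^a-(-1)^{a'}-1=\bigl((-1)^a-1\bigr)\bigl((-1)^{a'}+1\bigr).
$$
This is $-4$ for $(a,a')=(1,2)$, and $0$ otherwise. Therefore
$\bigl(\prod_{i\in S}D_i\bigr)(00)$ is a non-zero multiple of the sum of all words
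$0u0u'$, where $u$ and $u'$ are orderings of $S$. Its largest word is $l_S^2$, as
claimed.

By Lemma \ref{lead}, $l_S\in\Lambda$ and $h(l_S)=\infty$. By (\ref{cc}), the $2^r$
words $l_S$ are all the words of $y$-degree $1$ counted by $C$. This proves (a).

Now restrict to the alphabet $I_0$; this does not change $\fL$. Let $B^0$ and $C^0$ be
the corresponding analogues of $B$ and $C$. Cut a word counted by $C^0$ before each
letter $0$. The pieces are leading words of $y$-degree $1$, so they are among the
$l_S$. Hence $C^0\preceq(1-y\Pi)^{-1}$. On the other hand
$C^0=(H_{B^0}/\Pi)\cdot H_{\Sym\fL'}$. The first factor has constant term $1$ and
non-negative coefficients, by Lemma \ref{lead} (b) for $B^0$. Thus
$H_{\Sym\fL'}\preceq(1-y\Pi)^{-1}$. This gives (b), and together with (\ref{cc}) it
gives (c). $\Box$

\newpage
\begin{center}
{\bf CHAPTER 2. Sheaves over a finite field.}
\end{center}

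\section{Factorizable systems}

\subsection{} Let $M$ be a symmetric $I\times I$ matrix over $\BZ/2$. Choose signs
$b(i,j)$ with
$$
b(i,i)=-(-1)^{M_{ii}},\qquad b(i,j)b(j,i)=(-1)^{M_{ij}}\quad(i\neq j).
$$
For $\nu\in\BN[I]$ let $X_{\nu}$ be the affine space of tuples $(f_i)$ of monic
polynomials with $\deg f_i=\nu_i$. This is the colored configuration space of
\cite{fs}, \S 6. A point of $X_{\nu}$ is a finite subset of the line with a non-zero
element of $\BN[I]$ attached to each of its points; we call these elements {\em
clusters}. The space $X_{\nu}$ is stratified by the multiset of clusters. The smallest
stratum $\Delta\cong\BA^1$ contains the origin $0$.

On the open stratum consider the Kummer sheaf of $\chi$ and of the function
$$
\prod_{i<j}\Res(f_i,f_j)^{M_{ij}}\prod_i\disc(f_i)^{M_{ii}}.
$$
Since $-1$ is a square in $\BF_q$, the signs of resultants and discriminants do not
matter. Let $\CL_{\nu}$ be this sheaf shifted and twisted by $[|\nu|](|\nu|/2)$. It is
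perverse of weight $0$. Its Goresky--MacPherson extension to $X_{\nu}$ is denoted by
$\CI_{\nu}=\CI_{\nu}(M)$.

\subsection{}
\label{standard} Multiplication of polynomials $m:X_{\mu}\times X_{\nu}\lra
X_{\mu+\nu}$ is \'etale on the set of pairs $(f,g)$ with disjoint supports. A system
$\CF=(\CF_{\nu})$ of perverse sheaves, smooth along the strata, is {\em factorizable}
if over this set we are given isomorphisms
\begin{equation}
\label{fact}
m^*\CF_{\mu+\nu}\cong(\CF_{\mu}\boxtimes\CF_{\nu})\otimes
\chi\Bigl(\prod_{i\neq j}\Res(f_i,g_j)^{M_{ij}}\Bigr),
\end{equation}
satisfying the same associativity and commutativity constraints as the evident
isomorphisms for $\CL$.

Let $\CT\subset\BN[I]$ be a set containing $I$ and closed under passing to smaller
elements. Let $X_{\nu}^{\CT}$ be the open set where all clusters belong to $\CT$. We
call a system {\em standard} if it consists of perverse sheaves obtained from $\CL$ by
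the functors $j_!$, $j_*$, $j_{!*}$ for embeddings of such open sets. Standard systems
are factorizable and mixed, and the Verdier dual $D\CF$ of a standard system is
standard. Set
$$
Z(\CF;t)=\sum_{\nu}\tr\bigl(\Fr,R\Gamma_c(X_{\nu},\CF_{\nu})\bigr)\,t^{\nu};
$$
cohomology is always taken over $\overline{\BF}_q$.

A standard $\CF_{\nu}$ is equivariant under translations of the line, and under
dilations by squares, which contract $X_{\nu}$ to the origin. Hence
$R\Gamma(X_{\nu},\CF_{\nu})=(\CF_{\nu})_0$, and dually
\begin{equation}
\label{contr}
H_c^i(X_{\nu},D\CF_{\nu})=\bigl(H^{-i}(\CF_{\nu})_0\bigr)^*.
\end{equation}
In particular $H^i_c(X_{\nu},\CI_{\nu})$ is pure of weight $i$. Indeed, it has weights
$\leq i$, while the stalk on the right has weights $\leq-i$.

\subsection{}
\label{ks} We quote the following theorem over $\BC$. It is proved in \cite{ks},
\S 3.3, for bialgebras in an abelian braided category. We take the category of
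$\BZ[I]$-graded spaces with the braiding $b$; the graded components of the sheaves of
{\em loc. cit.} are the direct images of ours under $X_{\nu}\lra\Sym^{|\nu|}\BC$. The
computation of the stalks for $\fF$ and $\ff$ goes back to \cite{fs}, \S\S 6, 8.

{\bf Theorem.} {\em There is an equivalence $R\mapsto L(R)$ between connected
$\BN[I]$-graded braided bialgebras with finite dimensional components and factorizable
systems over $\BC$, under which surjections correspond to surjections, such that

(a) $R_{\nu}$ is the space of vanishing cycles of $L(R)_{\nu}$ along $\Delta$;

(b) the stalk $(L(R)_{\nu})_0$ is, functorially in $R$, the degree $\nu$ part of the
reduced bar complex of $R$, so that its $H^{-i}$ is $\Tor_i^R(\BC,\BC)_{\nu}$;

(c) $L(\fF)=j_!\CL$ and $L(\ff)=\CI$.}

\subsection{}
\label{spec} {\em The dimensions of the cohomology of the stalks of a standard sheaf
are the same over $\overline{\BF}_q$ and over $\BC$. The same holds for the cone of a
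canonical map between standard sheaves.}

This is the usual specialization argument (\cite{bbd}, 6.1). We recall why it applies
to every odd $p$. As in \cite{fs}, \S 6, our sheaves are the invariants, under a
product of symmetric groups, in the direct images of equivariant sheaves on
$\BA^{|\nu|}$. The latter are obtained by the same operations from Kummer sheaves on
the complement of the diagonals. The diagonal arrangement and its strata have smooth
compactifications over $\BZ$ with relative normal crossings boundary, obtained by
blowing up the intersections of diagonals. Quadratic Kummer sheaves are tame for $p$
odd. Hence, over the strict henselization of $\BZ_p$, the functors $Rj_*$ commute with
base change (\cite{d}, Appendix), and preserve the class of complexes whose cohomology
sheaves are successive extensions of Kummer sheaves on each stratum. The same is true
of $j_!$ and of truncations, and so of $j_{!*}$ by \cite{bbd}, 2.1.11.

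Together with \ref{ks}, this gives over $\overline{\BF}_q$ the Euler characteristics
\begin{equation}
\label{euler}
\sum_{\nu}\operatorname{eu}\bigl((\CI_{\nu})_0\bigr)\,t^{\nu}
=\sum_{i\geq0}(-1)^i(H_B-1)^i=H_B^{-1}.
\end{equation}

\subsection{Pure constituents}
\label{newcol} Let $\CF$ be a standard system. The sheaf $\gr^W\CF_{\nu}$ is
geometrically semisimple, so it splits canonically according to supports. By
translation invariance, the summand supported on $\Delta$ has the form
$P_{\nu}\otimes\Ql[1](1/2)$ for a Frobenius module $P_{\nu}$.

We introduce a new set of colors $I'$, with one color $\alpha$ for each eigenvalue
$\gamma_{\alpha}$ of Frobenius on each $P_{\nu}$, counted with multiplicity. We write
$\nu^{\alpha}$ for the corresponding $\nu$. The set $I'$ contains $I$, with
$\gamma_i=1$. Define a matrix $M'$ extending $M$ by
\begin{align*}
M'_{\alpha\beta}&=\sum_{i\neq j}M_{ij}\nu^{\alpha}_i\nu^{\beta}_j\qquad
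(\alpha\neq\beta),\\
M'_{\alpha\alpha}&=|\nu^{\alpha}|-1+\sum_iM_{ii}\nu_i^{\alpha}+
\sum_{i<j}M_{ij}\nu_i^{\alpha}\nu_j^{\alpha}.
\end{align*}
Let $B'$ be the algebra $B$ for $(I',M')$. For $n\in\BN[I']$ with
$\sum n_{\alpha}\nu^{\alpha}=\nu$ we have a finite map $a_n:X_n\lra X_{\nu}$, which
replaces a point of color $\alpha$ by the cluster $\nu^{\alpha}$.

\subsubsection{}
\label{pure} {\bf Lemma.} {\em The sheaf $\CF_{\nu}$ has the same composition factors
as $\bigoplus_na_{n*}\CI_n(M')$, where Frobenius is multiplied by
$\prod_{\alpha}\gamma_{\alpha}^{n_{\alpha}}$ on the $n$-th summand. In particular,}
$$
Z(\CF;t)=Z\bigl(\CI(M');(\gamma_{\alpha}t^{\nu^{\alpha}})_{\alpha}\bigr),\qquad
\sum_{\nu}\operatorname{eu}\bigl((\CF_{\nu})_0\bigr)\,t^{\nu}=
H_{B'}\bigl((t^{\nu^{\alpha}})_{\alpha}\bigr)^{-1}.
$$

{\bf Proof.} The functor $\gr^W$ and the decomposition by supports commute with
\'etale pullbacks and external products. So $\gr^W\CF$ is factorizable. Take the
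stratum with clusters $\nu(1),\ldots,\nu(k)$. The corresponding summand of
$\gr^W\CF_{\nu}$ is the intermediate extension of a local system on this stratum.

Pull the local system back to the space of distinct ordered points
$(v_1,\ldots,v_k)$. By (\ref{fact}) it becomes $\bigotimes_cP_{\nu(c)}$ tensored with
the Kummer sheaf of
$$
\prod_{c<c'}(v_c-v_{c'})^{\sum_{i\neq j}M_{ij}\nu(c)_i\nu(c')_j}.
$$
The transposition of two equal clusters $\mu$ acts by the flip of the factors
$P_{\mu}$ multiplied by three signs. The first is the Koszul sign $(-1)^{|\mu|-1}$: in
$\CF_{\mu}[-|\mu|]$ the summand on $\Delta$ sits in degree $|\mu|-1$. The second is
$(-1)^{\sum M_{ii}\mu_i}$; it comes from the square roots $\Res(f_i,g_i)$ of
$\disc(f_ig_i)/\disc(f_i)\disc(g_i)$. The third is
$(-1)^{\sum_{i<j}M_{ij}\mu_i\mu_j}$; it comes from the square root of the displayed
even power of $v_c-v_{c'}$.

Replace each $P_{\mu}$ by the sum of its Frobenius composition factors. Our local
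system becomes the sum of the direct images of the sheaves $\CL_n$ for the matrix $M'$,
twisted as stated. Finite direct images commute with intermediate extensions, and the
first assertion follows. The last formula follows from (\ref{euler}), since the origin
is the only point of $X_n$ above the origin. $\Box$

\section{The sheaf of divided squares}

\subsection{} Let $I_0\subset I$ be a finite set with $M_{ii}=0$ for $i\in I_0$, and
let $A$ and $\fL$ be as in \ref{defa}. Take $\CT=I\cup\{2i\ |\ i\in I_0\}$. Let
$\CG_{\nu}$ be the intermediate extension to $X_{\nu}$ of the restriction of
$j_!\CL_{\nu}$ to $X_{\nu}^{\CT}$. This is a standard system, with canonical
surjections $j_!\CL\lra\CG\lra\CI$. Set $\CE=D\CG$. It contains $\CI$.

\subsection{Lemma}
\label{ga} {\em Over $\BC$ we have $\CG=L(A^*)$.}

{\bf Proof.} Consider a factorizable quotient of $j_!\CL$ which coincides with
$j_!\CL$ in the degrees $\nu\in\CT$. By factorization it coincides with $j_!\CL$ on
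every $X_{\nu}^{\CT}$, so it surjects onto $\CG$. Thus $\CG$ is the smallest such
quotient. By \ref{ks}, it corresponds to the smallest quotient bialgebra of $\fF$
which coincides with $\fF$ in the degrees $\nu\in\CT$. The dual of this quotient is
the smallest sub-bialgebra of $\fF^*$ containing the letters and the words $ii$,
$i\in I_0$, which is $A$. $\Box$

Choose a homogeneous basis of $\fL$, and let $\nu^{\lambda}$ be the degree of a basis
vector $\lambda$. Let $k(\nu)$ be the largest number of distinct basis vectors whose
degrees add up to at most $\nu$.

\subsection{Theorem}
\label{sheaf} {\em (a) $\dim H^i_c(X_{\nu},\CE_{\nu})=\dim\Tor_i^{A^*}(\BC,\BC)_{\nu}$.

(b) There are numbers $c_{\lambda}$ with $|c_{\lambda}|=q$ such that
$$
Z(\CE;t)=Z(\CI;t)\prod_{\lambda}\bigl(1-c_{\lambda}t^{\nu^{\lambda}}\bigr).
$$

(c) The eigenvalues of Frobenius on $H^i_c(X_{\nu},\CE_{\nu})$ have absolute value at
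most $q^{(i+k(\nu))/2}$.}

{\bf Proof.} Part (a) follows from (\ref{contr}), \ref{ks}, \ref{spec} and Lemma
\ref{ga}. For the rest we determine the spaces $P_{\nu}$ of \ref{newcol} for $\CE$.

{\em Dimensions.} These are the same for $\CE$ and $\CG$. The stalks of $\CG$ at the
origin have the Euler series $H_A^{-1}$. So Lemmas \ref{pure} and \ref{frob} give
$H_{B'}=H_B\cdot H_{\Sym\fL}$. A color $\lambda$ with $\nu^{\lambda}\in2\BN[I]$ has
$M'_{\lambda\lambda}=1$, and $M'_{\lambda\alpha}=0$ for $\alpha\neq\lambda$. Adjoining
it multiplies $H_{B'}$ by $(1-t^{\nu^{\lambda}})^{-1}$. Moreover, the coefficient of
$t^{\nu}$ in $H_{B'}$ is $\dim P_{\nu}$ plus a number depending only on the colors of
smaller degree. By induction, $\dim P_{\nu}=\dim\fL_{\nu}$ for $|\nu|>1$. So we may
index $I'-I$ by the basis of $\fL$.

{\em Weights.} Let $|\nu|>1$ and $Q=H^1_c(X_{\nu},\CE_{\nu}/\CI_{\nu})$. By
contraction, $Q$ is the first cohomology of the costalk of $\CE_{\nu}/\CI_{\nu}$ at the
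origin. It is therefore $H^1_c$ of the largest subobject of $\CE_{\nu}/\CI_{\nu}$
supported on $\Delta$. Consequently its eigenvalues are among those on
$P_{\nu}\otimes H_c^1(\BA^1,\Ql[1](1/2))$, with multiplicities.

Let $J$ be the kernel of $R=A^*\lra\ff$, and let $R^+$ be the augmentation ideal. By
(\ref{contr}), \ref{ks} (b) and \ref{spec}, $\dim Q$ is the dimension of
$J/(R^+J+JR^+)$ in degree $\nu$. The dual of this space consists of the classes in
$A/B$ whose reduced coproduct lies in $B\otimes B$. It contains $\fL_{\nu}$ by Lemma
\ref{frob} (a). Hence $\dim Q=\dim P_{\nu}$, and the eigenvalues on $Q$ are exactly the
numbers
$$
c_{\lambda}=q^{1/2}\gamma_{\lambda},\qquad\nu^{\lambda}=\nu.
$$
The algebra $R$ is generated by the letters, so $H^1_c(X_{\nu},\CE_{\nu})=0$ by (a).
Thus $Q$ embeds in $H^2_c(X_{\nu},\CI_{\nu})$, which is pure of weight $2$. This gives
$|c_{\lambda}|=q$.

{\em Conclusion.} By the form of $M'$, the sheaf $\CI_n(M')$ is the external product
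of a sheaf $\CI_{\mu}(M)$ and, for each $\lambda$, the intermediate extension of the
sign local system on $\Sym^{n_{\lambda}}\BA^1$. The compactly supported cohomology of
the latter is, up to shift and twist, the sign component of
$H_c^{\bullet}(\BA^{n_{\lambda}})$. It vanishes for $n_{\lambda}\geq2$. For
$n_{\lambda}=1$ it is a line in degree $1$, on which Frobenius, multiplied by
$\gamma_{\lambda}$, acts by $c_{\lambda}$. Now Lemma \ref{pure} gives (b).

It also shows that every eigenvalue on $H^i_c(X_{\nu},\CE_{\nu})$ is the product of an
eigenvalue on some $H_c^{i-k}(X_{\mu},\CI_{\mu})$ and $k\leq k(\nu)$ numbers
$c_{\lambda}$. Its absolute value is $q^{(i-k)/2+k}$, which proves (c). $\Box$

\newpage
\begin{center}
{\bf CHAPTER 3. Moments.}
\end{center}

\section{The asymptotic formula}

\subsection{}
\label{setup} Fix $r\geq1$. For $S\subset[1,r]$ write $x_S=\prod_{i\in S}x_i$, and let
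$x^{(S)}$ be obtained from $x=(x_1,\ldots,x_r)$ by inverting the coordinates in $S$. Set
$$
F_d(x)=q^{-d/2}\sum_{f\in\CH_d}\prod_{i=1}^rL(x_iq^{-1/2},\chi_f),\qquad
F(z)=\sum_{d\geq0}F_d(x)y^d.
$$
For $d=2g+1$ the function $F_d$ is a polynomial. The functional equation of
$L(u,\chi_f)$ gives
\begin{equation}
\label{fe}
F_{2g+1}(x)=x_S^{2g}\,F_{2g+1}(x^{(S)}).
\end{equation}

Take $I=\{0,1,\ldots,r\}$, with $M_{0i}=M_{i0}=1$ for $i\in[1,r]$ and all other entries
zero. Let $U_{\nu}\subset X_{\nu}$ be the set where $f_0$ is squarefree and prime to
$f_1\cdots f_r$. It has the form $X_{\nu}^{\CT}$, and $\CL_{\nu}$ extends smoothly to
it. Let $\CS_{\nu}$ be the further extension by zero to $X_{\nu}$. It is perverse, since
$U_{\nu}$ is the complement of a hypersurface, and it has weights $\leq0$. Up to the
normalizing factor $(-q^{-1/2})^{|\nu|}$, its trace function is the Jacobi symbol
$\bigl(\frac{f_0}{f_1\cdots f_r}\bigr)$ for squarefree $f_0$, and zero otherwise. By
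the trace formula,
\begin{equation}
\label{trace}
Z(\CS;z)=F(-z).
\end{equation}

\subsection{Lemma}
\label{cont} {\em There are numbers $c_S$, $S\subset[1,r]$, with $|c_S|=q$ and the
following property. For every $\rho<\min(q^{-1/4},2^{-r})$ there is $\delta>0$ such
that the series
$$
\Phi(x,T)=\prod_S(1-c_Sx_S^2T)\cdot\sum_{g\geq0}F_{2g+1}(x)T^g
$$
converges uniformly for $|x_i|\leq1+\delta$, $|T|\leq\rho^2$.}

{\bf Proof.} Apply \ref{newcol} to $\CS$. We get colors $I'\supset I$, a matrix $M'$,
and numbers $\gamma_{\alpha}$ with $|\gamma_{\alpha}|\leq1$. Assign the monomial
$z^{\nu^{\alpha}}$ to the color $\alpha$. For $\nu_0=0$ the sheaf $\CS_{\nu}$ is
constant, so all new colors have positive $y$-degree.

The origin lies in $U_{\nu}$ only if $\nu_0=0$, or if $\nu_0=|\nu|=1$. Hence the stalks
of $\CS$ at the origin have the Euler series $\Pi^{-1}-y$. By Lemma \ref{pure},
$H_{B'}=\Pi/(1-y\Pi)$. So, with a suitable choice of the signs $b$, the alphabet $I'$
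and its subset $I_0=I$ satisfy all assumptions of \ref{star}.

Let $A$, $\fL$, $\Lambda$ and $\CE$ be attached to $(I',M',I_0)$. Let $G(z)$ be the
series $Z(\CE;t)$ evaluated at $t_{\alpha}=\gamma_{\alpha}z^{\nu^{\alpha}}$. By Lemma
\ref{pure}, Theorem \ref{sheaf} (b) and (\ref{trace}),
\begin{equation}
\label{gf}
G(z)=F(-z)\prod_{\lambda}(1-c_{\lambda}z^{\nu^{\lambda}}).
\end{equation}

Choose $\rho<\rho_1<\rho_2$ and $\delta>0$ such that
$$
\rho_2(2+\delta)^r<1,\qquad q\bigl(\rho_2(1+\delta)^r\bigr)^4<1.
$$
Consider the product of Theorem \ref{bound} at $s=q^{1/2}$,
$t_{\alpha}=z^{\nu^{\alpha}}$, where $x_i=1+\delta$ and $y=\rho_2$. By Lemma
\ref{count} (c) and the first inequality, $\sum_{l\in\Lambda}z^l$ converges. The same
lemma shows that, for $l\in\Lambda'$, the degree of $z^l$ in each $x_i$ is at most its
degree in $y$. If $h(l)<\infty$, then $(z^l)^{h(l)}$ has $y$-degree at least $4$, by
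Lemma \ref{count} (a). So $q(z^l)^{h(l)}<1$ by the second inequality. Therefore the
product converges.

By Lemma \ref{count} (b), $\fL$ is finite dimensional in each $y$-degree. Hence
$k(n)=o(d)$ uniformly over all $n\in\BN[I']$ of $y$-degree $d$, and
$q^{k(n)/2}=O((\rho_2/\rho_1)^d)$. Theorem \ref{sheaf} (a), (c) now shows that $G$
converges absolutely for $|x_i|\leq1+\delta$, $|y|\leq\rho_1$.

It remains to examine the product in (\ref{gf}). All $\nu^{\lambda}$ are even, and we
use Lemma \ref{count} (b) again. The factors of $y$-degree $\geq4$ have a convergent
product without zeros on our polydisc, by the same two inequalities. The factors of
$y$-degree $2$ have the form $1-c_Sx_S^2y^2$, at most one for each $S$; if some $S$ is
missing, we multiply by this factor with $c_S=q$. The factors of $y$-degree $0$ have the
form $1-cx_i^2$ with $|c|=q$, and do not vanish on the torus $|x_i|=1+\delta$.

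Take the part of (\ref{gf}) which is odd in $y$. We find that the coefficient of $T^g$
in $\Phi$ is $O(\rho_1^{-2g})$ on this torus. That coefficient is a polynomial in $x$,
so the bound holds on the polydisc by the maximum principle. $\Box$

\subsection{The main term}
\label{mainterm} Let $P$ denote a monic irreducible polynomial, and $|P|=q^{\deg P}$.
Set
$$
a(x)=(1-q^{-1})\sum_{m_1\cdots m_r=\square}\ \prod_{P|m_1\cdots m_r}(1+|P|^{-1})^{-1}
\prod_{i=1}^r(x_iq^{-1/2})^{\deg m_i},
$$
the sum being over monic $m_i$ whose product is a square. This is an Euler product
whose factor at $P$ begins with $1+|P|^{-1}\sum_{i\leq j}(x_ix_j)^{\deg P}$. It follows
that $a(x)\prod_{i\leq j}(1-x_ix_j)$ is holomorphic for $|x_i|<q^{1/4}$.

For a monic $m$ we have
$$
\sum_{d\geq0}\sum_{f\in\CH_d}\Bigl(\frac fm\Bigr)v^d=
(1-qv^2)\prod_{P|m}(1-v^{2\deg P})^{-1}\cdot
\sum_{f\ \mathrm{monic}}\Bigl(\frac fm\Bigr)v^{\deg f}.
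$$
If $m$ is not a square, the last sum is a polynomial of degree $<\deg m$. If $m$ is a
square, it equals $(1-qv)^{-1}\prod_{P|m}(1-v^{\deg P})$. After the polar part at
$v=q^{-1}$ is subtracted, the right hand side is $O(K^{\deg m})$ for
$|v|\leq q^{-1/2}$, with a constant $K$ depending on $q$. Summing over
$m=m_1\cdots m_r$, we get, for all sufficiently small $x$,
\begin{equation}
\label{small}
F_d(x)=q^{d/2}a(x)+O(1).
\end{equation}

\subsection{Theorem}
\label{main} {\em Let $q\equiv1\pmod4$ and $q>4^r$. Set
$\theta=\max(q^{3/4},2^rq^{1/2})$, so that $\theta<q$. For every $\epsilon>0$,
uniformly in $|x_1|=\ldots=|x_r|=1$,
$$
\sum_{f\in\CH_{2g+1}}\prod_{i=1}^rL(x_iq^{-1/2},\chi_f)=
q^{2g+1}\sum_{S\subset[1,r]}x_S^{2g}\,a(x^{(S)})+O_{q,r,\epsilon}\bigl((\theta+\epsilon)^{2g}\bigr).
$$
The sum over $S$ extends continuously across the poles of its terms. Its value at
$x=(1,\ldots,1)$ is a polynomial $P_r(g)$. In particular, (\ref{intro}) holds for
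$q\geq16^r$.}

{\bf Proof.} Choose $\rho$ with $q^{-1/2}<\rho<\min(q^{-1/4},2^{-r})$. By Lemma
\ref{cont}, the series $\Psi(x,T)=\sum_gF_{2g+1}(x)T^g$ continues meromorphically as
$\Phi/\prod_S(1-c_Sx_S^2T)$.

For small $x$, the factors with $S\neq\emptyset$ have no zeros in $|T|\leq\rho^2$. By
(\ref{small}), $\Psi$ has a pole at $T=q^{-1}$, since $a(0)\neq0$. Hence
$c_{\emptyset}=q$. The function
$$
e_{\emptyset}(x)=\bigl((1-qT)\Psi\bigr)\big|_{T=1/q}
=\Phi(x,q^{-1})\prod_{S\neq\emptyset}(1-c_Sx_S^2/q)^{-1}
$$
is meromorphic for $|x_i|<1+\delta$. It equals $q^{1/2}a(x)$ for small $x$, and
therefore everywhere.

Now let $|x_i|=1$ for all $i$, and set
$$
R_g(x)=\frac{1}{2\pi\sqrt{-1}}\int_{|T|=\rho^2}\Psi(x,T)\,\frac{dT}{T^{g+1}}.
$$
The possible poles of $\Psi$ lie on the circle $|T|=q^{-1}$, strictly inside the
contour. So $R_g$ is continuous in $x$, and $R_g=O(\rho^{-2g})$ uniformly. For generic
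$x$ the numbers $c_Sx_S^2$ are distinct, and the residue theorem gives
\begin{equation}
\label{exp}
F_{2g+1}(x)=\sum_Se_S(x)\,(c_Sx_S^2)^g+R_g(x)
\end{equation}
for some functions $e_S$, with $e_{\emptyset}$ as above.

Since $\rho^{-2}<q$, the exponentials with non-zero coefficients in such an expansion,
and their coefficients, are uniquely determined. Substitute (\ref{exp}) for $x^{(S)}$
into the right hand side of (\ref{fe}). The term $q^{1/2}a(x^{(S)})(qx_S^2)^g$ appears,
and it is generically non-zero. Hence $qx_S^2$ is one of the numbers
$c_{S'}x_{S'}^2$ for generic $x$. This forces $S'=S$, $c_S=q$ and
$e_S(x)=q^{1/2}a(x^{(S)})$.

Multiply (\ref{exp}) by $q^{g+1/2}$ and take $\rho$ close to $\min(q^{-1/4},2^{-r})$.
This gives the stated formula for generic $x$. Both $F_{2g+1}$ and $R_g$ are continuous
on the torus. So the sum over $S$ extends continuously, and the estimate holds
everywhere.

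Finally, put $x_i=\exp(\sqrt{-1}\,w_i\tau)$ with generic real $w_i$. The value of the
sum at $\tau=0$ is the constant term of its Laurent series in $\tau$, which is a
polynomial in $g$. The sum over $S$ is the expression given by the recipe of
\cite{cfkrs}, \cite{ak}, so this is the predicted polynomial. $\Box$

\end{document}
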